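# The sharp Plünnecke–Ruzsa inequality for convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manui, Ndiaye and Zvavitch found the best constant in a Plünnecke–Ruzsa inequality for anti-blocking bodies. We show that the same constant works for all convex bodies, in every dimension and for any number of summands. This determines the optimal constant in the Bobkov–Madiman inequality. We prove more generally a sharp inequality for every fractional partition of the summands. We also find the exact exponential order of the constants for Firey sums and for log-concave functions, and sharp or asymptotically sharp constants in V. Milman's volume-to-projection problem.

## 1. Introduction

A convex body is a nonempty compact convex set. We write $|K|$ for volume in $\mathbb R^n$, $V$ for mixed volume, and $K[j]$ for $j$ copies of $K$. The volume $|P_EK|$ of an orthogonal projection is taken in $E$, and equals $1$ if $E=\{0\}$. Throughout, $m\ge2$ and $|A|>0$.

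### Previous results

Let $c_{n,m}$ be the least constant such that all convex bodies in $\mathbb R^n$ satisfy
$$|A|^{m-1}\,|A+B_1+\dots+B_m|\le c_{n,m}\prod_{i=1}^m|A+B_i|. \tag{1}$$
For $k\in\mathbb Z_{\ge0}^m$ with $r=|k|:=\sum k_i\le n$, put
$$D(k)=\binom nr\prod_{i=1}^m\frac{\binom r{k_i}}{\binom n{k_i}},\qquad \zeta_{n,m}=\max_{|k|\le n}D(k).$$

- Bobkov and Madiman [BM] proved $c_{n,m}\le(m+1)^n$.
- Fradelizi, Madiman and Zvavitch [FMZ] proved $\zeta_{n,2}\le c_{n,2}\le\big(\frac{1+\sqrt5}2\big)^n$. They showed $c_{2,2}=1$ and $c_{3,2}=4/3$, and conjectured $c_{4,2}=3/2$.
- Ndiaye [N] proved $\zeta_{n,m}\le c_{n,m}<2^n$, with refinements such as $c_{n,3}<1.755^n$.
- Manui, Ndiaye and Zvavitch [MNZ, Theorem 9 and Corollary 10] proved that $\zeta_{n,m}$ is the best constant in (1) when $A,-B_1,\dots,-B_m$ are anti-blocking. In their notation, $D(k)=d_{n,m}(n-k_1,\dots,n-k_m)$.

For general bodies these bounds are exponentially far apart. In August 2026, the value of $c_{n,2}$ was recorded as unknown for all $n>3$ in [MMZZ].

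### New results

A *fractional partition* of $[m]=\{1,\dots,m\}$ is a finite family of sets $S_\ell\subset[m]$ with weights $\beta_\ell>0$ such that $\sum_{\ell:\,i\in S_\ell}\beta_\ell=1$ for every $i$. Empty and repeated sets are allowed. Put
$$D_\beta(k)=\binom nr\prod_\ell\left(\frac{\binom r{s_\ell}}{\binom n{s_\ell}}\right)^{\beta_\ell},\qquad r=|k|,\quad s_\ell=\sum_{i\in S_\ell}k_i .$$

**Theorem 1.** For every fractional partition of $[m]$ and all convex bodies $A,B_1,\dots,B_m\subset\mathbb R^n$,
$$\frac{|A+\sum_{i=1}^mB_i|}{|A|}\le\Big(\max_{|k|\le n}D_\beta(k)\Big)\prod_\ell\left(\frac{|A+\sum_{i\in S_\ell}B_i|}{|A|}\right)^{\beta_\ell}.$$
The constant is best possible, and it is at most $e^{n/e}$. In particular,
$$c_{n,m}=\zeta_{n,m}\qquad\text{for all }n\text{ and }m.$$

Thus $c_{4,2}=3/2$, as conjectured. Further values are $c_{5,2}=9/5$ and $c_{4,3}=27/16$. The known asymptotics of $\zeta_{n,2}$ [MNZ] give $c_{n,2}\sim\frac2{\sqrt{\pi n}}(4/3)^n$.

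Next let $1\le p\le\infty$ and $1/p+1/q=1$. The Firey sum of bodies containing the origin is defined by $h_{K\oplus_pL}=(h_K^p+h_L^p)^{1/p}$. For $p=\infty$ it is the convex hull of the union. Let $c_{n,m,p}$ be the best constant in (1) for such bodies, with $\oplus_p$ in place of $+$. Write
$$\Gamma_j=\Gamma\Big(1+\frac jq\Big),\qquad \varrho_{n,m,p}=\max_{|k|\le n}D(k)\frac{\Gamma_{n-|k|}\Gamma_n^{m-1}}{\prod_i\Gamma_{n-k_i}},\qquad \eta_m=\Big(\frac m{m-1}\Big)^{m-1}.$$
By [MNZ, Theorem 20 and Remark 21], $\varrho_{n,m,p}$ is the best constant in the anti-blocking case.

**Theorem 2.** We have $\varrho_{n,m,p}\le c_{n,m,p}\le(1+n/q)^m\varrho_{n,m,p}$, and
$$\lim_{n\to\infty}c_{n,m,p}^{1/n}=\eta_m\left(\frac{m-1}{m-\eta_m^{-p}}\right)^{(m-1)/p}.$$
For $p=\infty$ the limit is $\eta_m$. For $m=2$ and finite $p$ it is $4(2^{p+1}-1)^{-1/p}$.

The proof gives a sharp inequality, (8) below, for all bodies containing the origin. It contains the anti-blocking result.

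Now let $E$ be a subspace of codimension $d$, where $1\le d\le n-1$, and set $\theta(K)=|K|/|P_EK|$. In connection with a question of V. Milman, it was shown in [FGM] that $\theta$ need not be superadditive. Let $M_{n,d}$ be the least constant such that
$$\theta(A)+\theta(B)\le M_{n,d}\,\theta(A+B)$$
for all bodies with nonempty interior. Put
$$D_j=\binom{j+d}d\binom{n-j}d\Big/\binom nd\quad(0\le j\le n),\qquad R_{n,d}=\max_jD_j .$$
By [MNZ, Theorem 12], the best constant is $R_{n,d}$ when $A$ and $-B$ are anti-blocking and $E$ is a coordinate subspace. Here the anti-blocking hypothesis does affect the answer.

**Theorem 3.**

1. All convex bodies satisfy $\theta(A)\le R_{n,d}\,\theta(A+B)$, and this constant is best possible.
2. $R_{n,d}\le M_{n,d}\le\max_j(D_j+D_{n-j})$. In particular, $M_{n,d}=R_{n,d}$ if $d>n/2$.
3. For fixed $d$ and $n\to\infty$, we have $M_{n,d}\sim2R_{n,d}\sim2(n/4)^d/d!$. For hyperplanes, $M_{n,1}\sim n/2$.

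Finally, let $\mathcal C_n$ be the class of upper semicontinuous log-concave functions $f:\mathbb R^n\to[0,1]$ with $f(0)=1$ that vanish at infinity. Let $(f\star g)(x)=\sup_yf(y)g(x-y)$. For $m=2$, the next inequality was proved in [MMZZ] with constant $26^n$, as part of a result on more general convolutions.

**Theorem 4.** For $f,g_1,\dots,g_m\in\mathcal C_n$,
$$\Big(\int f\Big)^{m-1}\int f\star g_1\star\dots\star g_m\le\eta_m^n\prod_{i=1}^m\int f\star g_i .$$
The base $\eta_m$ is optimal. For $m=2$, the best constant lies between $\binom n{\lfloor n/2\rfloor}$ and $2^n$.

We do not determine the exact constants in Theorem 2 for $p>1$, in Theorem 3(2) for $d\le n/2$, or in Theorem 4.

### Method and credit

We compare volume polynomials coefficient by coefficient, as in [FMZ, N]. The extremal bodies in Section 3 are of the type used there and in [MNZ].

The comparison rests on Proposition 5. Its case of a partition into two sets is due to Hu and Xiao [HX, §2.2]. They obtained it by restricting the reverse Khovanskii–Teissier inequality of Lehmann and Xiao [LX] to a complete intersection. That case already suffices to determine $c_{n,2}$, a consequence that seems to have gone unnoticed. Iterating it does not give the sharp constants for $m\ge3$.

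Our proof of Proposition 5 uses the same restriction, together with the Monge–Ampère argument of Popovici [P] and [LX]. The proposition may overlap with the recent work of Huh, Michałek, Wang and Xiao [HMWX] on correlation inequalities for volume polynomials. We prove it in full but claim no priority for it. The contributions of this paper are Theorems 1–4.

## 2. A mixed volume inequality

We use two published theorems.

**Finner's inequality** [Fi]. Let $(S_\ell,\beta_\ell)$ be a fractional partition of $[m]$, let $\Omega$ be a finite set, and let $f_\ell:\Omega^{S_\ell}\to[0,\infty)$. Then
$$\sum_{x\in\Omega^m}\prod_\ell f_\ell(x|_{S_\ell})^{\beta_\ell}\le\prod_\ell\Big(\sum_{y\in\Omega^{S_\ell}}f_\ell(y)\Big)^{\beta_\ell}. \tag{2}$$

**Yau's theorem** [Y]. Let $(Y,\omega_0)$ be a compact connected Kähler manifold of dimension $r$. Every smooth positive volume form of total mass $\int_Y\omega_0^r$ equals $\omega^r$ for some Kähler form $\omega$ cohomologous to $\omega_0$.

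**Proposition 5.** Let $1\le r\le n$, and let $A,K_1,\dots,K_r\subset\mathbb R^n$ be convex bodies. For $S\subset[r]$, put
$$T_S=\frac{r!}{(r-|S|)!}\cdot\frac{V\big((K_j)_{j\in S},A[n-|S|]\big)}{|A|}.$$
Then $T_{[r]}\le\prod_\ell T_{S_\ell}^{\beta_\ell}$ for every fractional partition of $[r]$.

*Proof.* **Step 1: linear algebra.** Let $v_1,\dots,v_r$ be vectors in a Hermitian space. Let $G(S)$ be the Gram determinant of $(v_j)_{j\in S}$, with $G(\emptyset)=1$. Put $\delta_j=\operatorname{dist}(v_j,\operatorname{span}\{v_i:i<j\})$. Gram–Schmidt orthogonalization gives
$$G(S)=\prod_{j\in S}\operatorname{dist}\big(v_j,\operatorname{span}\{v_i:i\in S,\ i<j\}\big)^2\ge\prod_{j\in S}\delta_j^2,$$
with equality for $S=[r]$. Hence
$$G([r])\le\prod_\ell G(S_\ell)^{\beta_\ell}. \tag{3}$$

Now let $\omega,\chi_1,\dots,\chi_r$ be positive definite $(1,1)$-forms on $\mathbb C^r$, and define
$$\tau_S=\frac{r!}{(r-|S|)!}\cdot\frac{\bigwedge_{j\in S}\chi_j\wedge\omega^{r-|S|}}{\omega^r}.$$
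Choose coordinates in which $\omega=\sqrt{-1}\sum_a dz_a\wedge d\bar z_a$, and declare the $dz_a$ orthonormal. Write $\chi_j=\sqrt{-1}\sum_{a=1}^rv_{j,a}\wedge\bar v_{j,a}$ with $(1,0)$-forms $v_{j,a}$. By multilinearity and the Cauchy–Binet formula,
$$\tau_S=\sum_{a\in[r]^S}\det\big(\langle v_{i,a_i},v_{j,a_j}\rangle\big)_{i,j\in S}.$$
Apply (3) to each term of $\tau_{[r]}$, and then apply (2). This gives
$$\tau_{[r]}\le\prod_\ell\tau_{S_\ell}^{\beta_\ell}. \tag{4}$$

**Step 2: passing to dimension $r$.** The numbers $T_S$ are continuous in the bodies and invariant under a common dilation. We may therefore assume that all bodies are full-dimensional rational polytopes.

By projective toric resolution [CLS, §11.1], there is a lattice polytope $Q$ whose normal fan $\Sigma$ is smooth and refines the normal fans of all the bodies. Add $\varepsilon Q$ to each body, with $\varepsilon>0$ small and rational, and clear denominators. We may thus assume that all bodies are lattice polytopes with normal fan $\Sigma$.

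Each such polytope $P$ defines a very ample line bundle $L_P$ on the smooth projective toric variety $X_\Sigma$ [CLS, §6.1]. Their intersection numbers are [Fu, §5.4]
$$L_{P_1}\cdots L_{P_n}=n!\,V(P_1,\dots,P_n).$$
Let $Y$ be the intersection of $n-r$ general divisors in the linear system of $L_A$, with $Y=X_\Sigma$ if $r=n$. By Bertini's theorem, $Y$ is smooth and connected of dimension $r\ge1$. Choose Kähler forms $\omega_0\in c_1(L_A|_Y)$ and $\chi_j\in c_1(L_{K_j}|_Y)$. Then
$$\int_Y\bigwedge_{j\in S}\chi_j\wedge\omega_0^{r-|S|}=n!\,V\big((K_j)_{j\in S},A[n-|S|]\big). \tag{5}$$

**Step 3: integration.** By Yau's theorem, there is a Kähler form $\omega$ cohomologous to $\omega_0$ such that $\omega^r$ is a constant multiple of $\chi_1\wedge\dots\wedge\chi_r$. Define the positive smooth functions $\tau_S$ on $Y$ as in Step 1. Let $\mu$ be the probability measure proportional to $\omega^r$.

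The integrals in (5) depend only on cohomology classes, so $\int\tau_S\,d\mu=T_S$. The function $\tau_{[r]}$ is constant and therefore equals $T_{[r]}$. By (4) and Jensen's inequality,
$$\log T_{[r]}\le\sum_\ell\beta_\ell\int\log\tau_{S_\ell}\,d\mu\le\sum_\ell\beta_\ell\log T_{S_\ell}.\qquad\square$$

## 3. Proof of Theorem 1

**Upper bound.** Write
$$\frac{|A+\sum_it_iB_i|}{|A|}=\sum_kw(k)\,t_1^{k_1}\cdots t_m^{k_m}.$$
Then $w(k)=0$ for $|k|>n$. For $r=|k|\le n$,
$$w(k)=\frac{n!}{(n-r)!\,k!}\cdot\frac{V(B_1[k_1],\dots,B_m[k_m],A[n-r])}{|A|},\qquad k!=\prod_i k_i!.$$
Let $k^S$ be obtained from $k$ by setting the entries outside $S$ to zero. We claim that, for $|k|\le n$,
$$w(k)\le D_\beta(k)\prod_\ell w(k^{S_\ell})^{\beta_\ell}. \tag{6}$$

This is trivial for $k=0$. Otherwise, let $K_1,\dots,K_r$ list each $B_i$ exactly $k_i$ times. Let $\widetilde S_\ell\subset[r]$ index the copies of those $B_i$ with $i\in S_\ell$. Then $(\widetilde S_\ell,\beta_\ell)$ is a fractional partition of $[r]$, and $|\widetilde S_\ell|=s_\ell$. In the notation of Proposition 5,
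$$T_{[r]}=\frac{k!\,w(k)}{\binom nr},\qquad T_{\widetilde S_\ell}=\frac{\binom r{s_\ell}}{\binom n{s_\ell}}\,(k^{S_\ell})!\;w(k^{S_\ell}).$$
Since $\prod_\ell\big((k^{S_\ell})!\big)^{\beta_\ell}=k!$, the proposition gives (6).

Bound $D_\beta(k)$ by its maximum, sum over $k$, and apply (2) with $\Omega=\{0,\dots,n\}$. The sum of $w(k)$ over all $k$ supported in $S$ is $|A+\sum_{i\in S}B_i|/|A|$. This proves the inequality.

**Sharpness.** Fix $k$ with $r=|k|\le n$, and take
$$A=A_{n,r}:=\{(x,z)\in\mathbb R_+^r\times\mathbb R_+^{n-r}:\ \|x\|_\infty+\|z\|_\infty\le1\}.$$
Its volume is
$$|A_{n,r}|=\int_{[0,1]^{n-r}}(1-\|z\|_\infty)^r\,dz=\binom nr^{-1}.$$
Split the first factor into coordinate subspaces, $\mathbb R^r=F_1\oplus\dots\oplus F_m$, with $\dim F_i=k_i$. Let $Q_i$ be the unit cube of $F_i$ with a vertex at the origin, and put $B_i=tQ_i$.

For $S\subset[m]$, let $F_S=\bigoplus_{i\in S}F_i$ and $s=\dim F_S$. The projection $P_{F_S^\perp}A$ is a copy of $A_{n-s,r-s}$. Contracting $F_S$ by the factor $1/t$ shows that
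$$\lim_{t\to\infty}\frac{|A+\sum_{i\in S}B_i|}{t^s|A|}=\frac{|P_{F_S^\perp}A|}{|A|}=\frac{\binom nr}{\binom{n-s}{r-s}}=\frac{\binom ns}{\binom rs}. \tag{7}$$
Since $\sum_\ell\beta_\ell s_\ell=r$, the powers of $t$ cancel between the two sides of the inequality. Hence every admissible constant is at least $D_\beta(k)$.

**The uniform bound.** We have $\binom rs/\binom ns\le(r/n)^s$ and $\binom nr(r/n)^r(1-r/n)^{n-r}\le1$. Therefore, with $0^0=1$,
$$D_\beta(k)\le\binom nr\Big(\frac rn\Big)^r\le\Big(1-\frac rn\Big)^{-(n-r)}\le e^{n/e}.$$

The partition into singletons has $D_\beta=D$, which gives $c_{n,m}=\zeta_{n,m}$. $\square$

## 4. Proof of Theorem 2

For $p=1$ the two bounds follow from Theorem 1. In proving them we may therefore assume $q<\infty$.

**Upper bound.** Define
$$U_p(A,B)=\sum_{j=0}^n\frac{\Gamma_{n-j}\Gamma_j}{\Gamma_n}\binom njV(A[n-j],B[j]).$$
We prove that
$$|A|^{m-1}\,|A\oplus_pB_1\oplus_p\dots\oplus_pB_m|\le\varrho_{n,m,p}\prod_{i=1}^mU_p(A,B_i). \tag{8}$$
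If $A$ and $-B$ are anti-blocking, then $U_p(A,B)=|A\oplus_pB|$ by [MNZ, Lemma 15]. So (8) contains the anti-blocking theorem.

Put $B_0=A$ and $K=B_0\oplus_p\dots\oplus_pB_m$. Then
$$K=\bigcup\Big\{\sum_{i=0}^mt_iB_i:\ t\in\mathbb R_+^{m+1},\ \|t\|_q\le1\Big\}, \tag{9}$$
because the right side is compact and convex and has the required support function.

Let $\xi_0,\dots,\xi_m$ be independent random variables with $\mathbb P(\xi_i\ge t)=e^{-t^q}$ for $t\ge0$. Then $\mathbb E\,\xi_i^j=\Gamma_j$. If the gauge $\|x\|_K$ is finite, (9) gives $x\in\sum t_iB_i$ for some $t$ with $\|t\|_q\le\|x\|_K$. Every $B_i$ contains the origin, so
$$\mathbb P\Big(x\in\sum_i\xi_iB_i\Big)\ge\mathbb P(\xi_i\ge t_i\text{ for all }i)\ge e^{-\|x\|_K^q}.$$
Integrate over $x$ and use $\int e^{-\|x\|_K^q}dx=\Gamma_n|K|$. This yields
$$\Gamma_n|K|\le\mathbb E\Big|\sum_i\xi_iB_i\Big|=|A|\sum_{|k|\le n}w(k)\,\Gamma_{n-|k|}\prod_{i=1}^m\Gamma_{k_i}.$$
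By (6) for singletons and the definition of $\varrho_{n,m,p}$,
$$\frac{|K|}{|A|}\le\varrho_{n,m,p}\sum_{|k|\le n}\prod_{i=1}^m\frac{\Gamma_{n-k_i}\Gamma_{k_i}}{\Gamma_n}\,w(k^{\{i\}})\le\varrho_{n,m,p}\prod_{i=1}^m\frac{U_p(A,B_i)}{|A|}.$$
This is (8).

The beta integral and (9) give
$$U_p(A,B)=\Big(1+\frac nq\Big)\int_0^1\big|(1-u)^{1/q}A+u^{1/q}B\big|\,du\le\Big(1+\frac nq\Big)|A\oplus_pB|.$$
The upper bound on $c_{n,m,p}$ follows.

**Lower bound.** Use the bodies $A_{n,r}$ and $B_i=tQ_i$ of Section 3. Firey addition is continuous and commutes with linear maps. After contracting $F_S$ by $1/t$, the Firey sum of $A$ and the $B_i$, $i\in S$, therefore converges to the Firey sum of $P_{F_S^\perp}A$ and the $Q_i$, $i\in S$.

These limiting bodies lie in mutually orthogonal subspaces, so the $q$-th powers of their gauges add. Integrating $e^{-\|x\|^q}$ shows that the limit (7) is multiplied by $\Gamma_{n-s}\prod_{i\in S}\Gamma_{k_i}/\Gamma_n$. Taking $S=[m]$ and $S=\{i\}$ gives
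$$c_{n,m,p}\ge\rho(k):=D(k)\frac{\Gamma_{n-r}\Gamma_n^{m-1}}{\prod_i\Gamma_{n-k_i}}.$$

**The exponential rate.** Now let $1\le p\le\infty$. We have
$$D(k)=\frac{r!^{\,m-1}}{\prod_i(r-k_i)!}\cdot\frac{\prod_i(n-k_i)!}{n!^{\,m-1}(n-r)!}.$$
Put $\phi(u)=u\log u$, $y_i=k_i/n$ and $x=r/n$. Stirling's formula gives, uniformly in $k$,
$$\frac{\log\rho(k)}n=(m-1)\phi(x)-\sum_i\phi(x-y_i)+\frac1p\Big(\sum_i\phi(1-y_i)-\phi(1-x)\Big)+O\Big(\frac{\log n}n\Big).$$
For fixed $x\le1$, the function $y\mapsto\phi(1-y)/p-\phi(x-y)$ is concave on $[0,x]$. The main term is therefore maximized when the $y_i$ are equal. Hence $n^{-1}\log\varrho_{n,m,p}$ converges to the maximum on $[0,1/m]$ of
$$g(y)=my\log\eta_m+\frac1p\big(m\phi(1-y)-\phi(1-my)\big).$$

For $p=\infty$ this maximum is $\log\eta_m$. For finite $p$, the derivative
$$g'(y)=m\log\eta_m+\frac mp\log\frac{1-my}{1-y}$$
is decreasing and vanishes when $1-y=(m-1)/(m-\eta_m^{-p})$. At that point, $g(y)=\log\eta_m+\frac{m-1}p\log(1-y)$. $\square$

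## 5. Proof of Theorem 3

**Parts 1 and 2.** Write
$$|A+sB|=\sum_{j=0}^nu_js^j,\qquad|P_E(A+sB)|=\sum_{j=0}^{n-d}v_js^j.$$
Let $Q$ be a unit cube in $E^\perp$. The coefficient of $t^d$ in $|A+sB+tQ|$ is $|P_E(A+sB)|$. Apply (6) to $B_1=B$ and $B_2=Q$, with the partition into singletons and $k=(j,d)$. Since $D(j,d)=D_j$, we get $\theta(A)v_j\le D_ju_j$.

Sum over $j$, and repeat with $A$ and $B$ exchanged:
$$\theta(A)\,|P_E(A+B)|\le\sum_{j=0}^nD_ju_j,\qquad\theta(B)\,|P_E(A+B)|\le\sum_{j=0}^nD_{n-j}u_j .$$
As $\sum_ju_j=|A+B|$, both upper bounds follow. Moreover, $D_j=0$ for $j>n-d$. So if $d>n/2$, at most one of $D_j$ and $D_{n-j}$ is nonzero.

For sharpness, use the construction of Section 3 with $k=(j,d)$, $F_2=E^\perp$ and $B=tQ_1$. As $t\to\infty$,
$$\frac{\theta(A)}{\theta(A+B)}\longrightarrow\frac{|A|\,|P_{(F_1\oplus F_2)^\perp}A|}{|P_{F_1^\perp}A|\,|P_{F_2^\perp}A|}=D_j .$$
By continuity, $B$ may be thickened to have nonempty interior. This proves that part 1 is sharp and that $M_{n,d}\ge R_{n,d}$.

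**Part 3.** We have
$$D_j\le\frac{((n+d)/2)^{2d}}{d!^2\binom nd}.$$
For fixed $d$, this is asymptotically an equality at $j=\lfloor n/2\rfloor$. Thus $R_{n,d}\sim(n/4)^d/d!$. Part 2 gives $M_{n,d}\le2R_{n,d}$, so it remains to construct matching examples.

Write $n=2a+b+d$, and use coordinates
$$(x,y,z,u)\in\mathbb R^a\times\mathbb R^a\times\mathbb R^b\times\mathbb R^d,\qquad E=\{u=0\}.$$
Let $\|\cdot\|$ be the $\ell_1$ norm. Inside the nonnegative orthant, define
$$A_\varepsilon=\{\|x\|+\|z\|+\max(\|y\|/\varepsilon,\|u\|)\le1\},$$
$$B_\varepsilon=\{\|y\|+\|z\|+\max(\|x\|/\varepsilon,\|u\|)\le1\}.$$
We use the Dirichlet integral $\int_{\Delta_N}(1-\|v\|)^l\,dv=l!/(N+l)!$ over the standard simplex $\Delta_N\subset\mathbb R^N$. It gives
$$|A_\varepsilon|=\frac{\varepsilon^a}{n!}\binom{a+d}d,\qquad|P_EA_\varepsilon|=\frac{\varepsilon^a}{(n-d)!}.$$
Hence, independently of $\varepsilon$,
$$\theta(A_\varepsilon)=\theta(B_\varepsilon)=\binom{a+d}d\frac{(n-d)!}{n!}.$$
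For fixed $b$ and $d$, this tends to $1/(2^dd!)$ as $a\to\infty$.

As $\varepsilon\to0$, the sum $A_\varepsilon+B_\varepsilon$ converges to the following subset of the orthant:
$$C=\{\|x\|\le1,\ \|y\|\le1,\ \|z\|+\|u\|\le(1-\|x\|)+(1-\|y\|)\}.$$
By the binomial theorem and the Dirichlet integral, $|C|=J_{b+d}$ and $|P_EC|=J_b$, where
$$J_h=\sum_{l=0}^h\frac1{(a+l)!\,(a+h-l)!}\sim\frac{h+1}{a!^2\,a^h}\qquad(a\to\infty).$$
Therefore
$$M_{n,d}\ge2\binom{a+d}d\frac{(n-d)!}{n!}\cdot\frac{J_b}{J_{b+d}}\sim\frac{b+1}{b+d+1}\cdot\frac{2(n/4)^d}{d!}. \tag{10}$$
Choose $b\in\{b_0,b_0+1\}$ according to the parity of $n-d$. Let $n\to\infty$, and then let $b_0\to\infty$. $\square$

For $a=b=d=1$, (10) gives $M_{4,1}\ge12/7>3/2=R_{4,1}$. So the anti-blocking constant fails for general bodies already in $\mathbb R^4$.

## 6. Proof of Theorem 4

Since $D(k)=1$ when $|k|=n$, summing (6) over these $k$ recovers Ruzsa's inequality for convex bodies (see [FMZ, N]):
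$$|X|^{m-1}|Y_1+\dots+Y_m|\le\prod_i|X+Y_i|. \tag{11}$$
We combine it with a rescaling used for bodies in [N] and the tensor power trick. We may assume $\int f>0$.

For $F\in\mathcal C_n$, let $F^{[t]}=\{F\ge e^{-t}\}$, which is a convex body. Then
$$e^{-t}|F^{[t]}|\le\int F=\int_0^\infty e^{-u}|F^{[u]}|\,du .$$
Put $N=2n+2$. By Markov's inequality, at least half the mass of $u^ne^{-u}\,du$ lies in $[0,N]$. By log-concavity, $|F^{[u]}|/u^n$ is nonincreasing. So at least half the mass of $e^{-u}|F^{[u]}|\,du$ also lies in $[0,N]$. Consequently, some integer $s\in[1,N]$ satisfies
$$\int F\le2eN\,e^{-s}|F^{[s]}|. \tag{12}$$

Choose such an integer $s$ for $f$, and such an integer $t$ for $H=f\star g_1\star\dots\star g_m\in\mathcal C_n$. The supremum defining $H$ is attained wherever $H>0$. Rounding levels upwards shows that $H^{[t]}$ is covered by the sets
$$Z=f^{[t_0]}+g_1^{[t_1]}+\dots+g_m^{[t_m]},\qquad t_i\in\{0,\dots,N\},\quad\sum_{i=0}^mt_i\le t+m+1.$$
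For one of these sets,
$$\int H\le2eN\,\big(e(N+1)\big)^{m+1}e^{-(t_0+\dots+t_m)}|Z|. \tag{13}$$

Apply (11) with
$$X=\Big(1-\frac1m\Big)f^{[s]},\qquad Y_i=\frac1mf^{[t_0]}+g_i^{[t_i]}.$$
Here $\sum_iY_i=Z$. By log-concavity,
$$X+Y_i\subset(f\star g_i)^{[(1-1/m)s+t_0/m+t_i]}.$$
Thus
$$\eta_m^{-n}\,|f^{[s]}|^{m-1}|Z|\le e^{(m-1)s+t_0+\dots+t_m}\prod_i\int f\star g_i .$$
Together with (12) and (13), this proves the inequality with an extra factor $P_m(n)$, a polynomial in $n$.

Apply this weaker inequality to the tensor powers $f^{\otimes L},g_i^{\otimes L}\in\mathcal C_{nL}$. Tensor powers commute with $\star$, and all integrals are raised to the power $L$. Take $L$-th roots and let $L\to\infty$. The factor $P_m(nL)^{1/L}$ tends to $1$, which proves the inequality.

For the lower bound, take $f=e^{-\|x\|_A}$ and $g_i=e^{-\|x\|_{B_i}}$. The operation $\star$ then corresponds to $\oplus_\infty$, and each integral is $n!$ times the corresponding volume. So the best constant is at least $c_{n,m,\infty}\ge\varrho_{n,m,\infty}$. By Theorem 2, the $n$-th root of this quantity tends to $\eta_m$. For $m=2$,
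$$\varrho_{n,2,\infty}=\max_{k_1+k_2\le n}\binom{k_1+k_2}{k_1}=\binom n{\lfloor n/2\rfloor}.\qquad\square$$
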